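\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\begin{document}

\title{Nonflowable germs tangent to the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{32H50, 37C15}
\keywords{Germs tangent to the identity, flows, topological conjugacy.}

\begin{abstract}
We show that a generic holomorphic germ of $(\C^2,0)$ tangent to the
identity, of any given order, has horseshoes in every neighbourhood of
the origin. Such a germ is not topologically conjugate to the time one
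of any flow. This disproves the extension of Camacho's theorem to
several variables conjectured by Abate and Tovena.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic germ $F$ of $(\C^n,0)$ is {\em tangent to the identity},
of {\em order} $k\geq2$, if
$$
F(p)=p+P(p)+O(|p|^{k+1}),
$$
where $P\neq0$ is a homogeneous polynomial map of degree $k$. We regard
$P$ as a vector field. For $n=1$, C. Camacho \cite{C} and
A. A. Shcherbakov \cite{S} proved that $F$ is topologically conjugate to
the time one of $P$. For $n\geq2$ much is known about the orbits which
converge to the origin (\cite{E}, \cite{H}, \cite{A1}), and much less
about the dynamics in a full neighbourhood.

A line through $0$ which $P$ maps into itself is a {\em characteristic
direction}. It is {\em nondegenerate} if $P$ does not vanish identically
on it. M. Abate and F. Tovena conjectured in \cite{AT} that a generic germ
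tangent to the identity, for instance one with only nondegenerate
characteristic directions, is topologically conjugate to the time one of
a homogeneous vector field; see also \cite{A2}. This was a motivation for
their study of the real flows of such fields. (The closest result known to
us is due to M. Astorg and L. Boc Thaler \cite{AB}, who found topological
invariants and wandering domains for certain skew products tangent to the
identity. These form a class of infinite codimension.) We shall show that
in dimension two the generic germ is a counterexample.

Call a germ {\em flowable} if it is the time one of a continuous local
flow fixing $0$. This property is invariant under topological conjugacy.
Say that $F$ has {\em small horseshoes} if for any neighbourhood $U$ of $0$
there are an integer $L\geq1$ and a compact set $\Lambda=F^L(\Lambda)$
such that
\begin{itemize}
\item all the iterates of $\Lambda$ by $F$ lie in $U$;
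\item $F^L\vert_\Lambda$ is conjugate to the shift on $\{0,1\}^\Z$;
\item a point of $\Lambda$ fixed by $F^{jL}$ ($j\geq1$) is isolated among
all the fixed points of $F^{jL}$.
\end{itemize}

{\em A germ with small horseshoes is not flowable.} Indeed, suppose $F$ is
the time one of $\{\varphi^t\}$. Take $U$ small and $p\in\Lambda$ of
period two for $F^L$. For small $t$ the point $\varphi^t(p)$ is fixed by
$F^{2L}$, and so equals $p$. This forces $F(p)=p$, which is false.

For $n=2$, call $F$ {\em simple} if it has exactly $k+1$ characteristic
directions, all nondegenerate. This is a nonempty Zariski open condition on
$P$. Let $\BB_k$ be the space of bounded holomorphic maps
$F(p)=p+O(|p|^k)$ from the unit ball of $\C^2$ to $\C^2$, with the uniform
topology.

\begin{Theorem}\label{main}
(1) For any $k\geq2$ there is an open and dense subset of $\BB_k$ whose
elements have small horseshoes. In particular none of them is
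topologically conjugate near $0$ to the time one of a vector field,
homogeneous or not.

(2) Any simple germ which extends to a holomorphic automorphism of $\C^2$
has small horseshoes.
\end{Theorem}

We take the notion of flowability from S. Matsumoto's paper \cite{M} on Reeb
homeomorphisms, and our proof has a parallel there, although no result of that paper is needed. He attaches a
time coordinate to each of two families of orbits which are not separated
in the orbit space. Their difference is a transit time tending to
infinity. Where it is monotone the two systems of level curves are
transverse, and its oscillation restricts the possible flows. For us the
two families are the attracting and the repelling parabolic curves of $F$.
They can be compared in two ways. Along orbits with a long transit near
the origin, the two time coordinates are transverse. Where two petals
overlap, the gap between the curves oscillates with the time modulo $\Z$.
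The oscillation is what allows us to close up the transits.

Sect.\ 2 studies the flow of $P$ and the parabolic curves, and Sect.\ 3
contains the proof of Theorem \ref{main}. In Sect.\ 4 we give polynomial
counterexamples with only nondegenerate characteristic directions in every
dimension $n\geq2$, and show that no finite jet determines the topological
type of a simple germ. We prove genericity only for $n=2$.

\section{Preliminaries}

Let $F$ be simple of order $k$, and put $\nu=k-1$, $a=1/\nu$. We first
recall the description of the orbits of $P=(P_1,P_2)$ as geodesics
(\cite{AT}). Choose linear coordinates $(x,y)$ in which the line $x=0$ is
not characteristic, and let $v=y/x$. The equation $\dot p=P(p)$ reads
$$
\dot x=x^kA(v),\qquad \dot v=x^\nu Q(v),
$$
where $A(v)=P_1(1,v)$ and $Q(v)=P_2(1,v)-vA(v)$. The polynomial $Q$ has
$k+1$ simple roots $v_j$, and $A(v_j)\neq0$. Put
$$
\alpha_j=-\nu A(v_j)/Q'(v_j),\qquad \lambda_j=1/\alpha_j.
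$$
Call $v_j$ a {\em saddle} if $\re\lambda_j>0$. The residue theorem for
$A/Q$ gives $\sum\alpha_j=\nu$, so there is at least one saddle.

Let $X$ be the sphere $\PP^1$ punctured at the points $v_j$. The multivalued
form $\prod(v-v_j)^{\alpha_j-1}dv$ is regular and nonzero on $X$, including
at $\infty$. Its local primitives define a complex affine structure on $X$.
A {\em geodesic} is a nonconstant curve which is an affine function of a
real parameter in these charts. Equivalently, it solves
$$
\ddot v=\dot v^2\sum_j\frac{1-\alpha_j}{v-v_j}
=\dot v^2\,\frac{\nu A+Q'}{Q}.
$$
The solutions of $P$ satisfy this equation. The map $p\mapsto(v,\dot v)$ is
a $\nu$-fold covering from the complement of the characteristic lines onto
the space of nonzero tangent vectors of $X$. Hence each geodesic is the
projection of $\nu$ solutions of $P$.

If $\alpha_j$ is not a negative integer, termwise integration gives a local
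coordinate $u$ centred at $v_j$ such that the branches of $u^{\alpha_j}$
are affine charts. The next lemma is proved by enlarging a disc, as is
customary for flat surfaces (cf.\ \cite{V}).

\begin{lemma}\label{geodesic}
(1) If a geodesic tends to $v_j$ as $t$ tends to a finite value $t_0$, then
$v_j$ is a saddle and $u={\rm const}\cdot|t-t_0|^{\lambda_j}$ along it.

(2) There is a geodesic, defined on a bounded open interval, which tends to
a saddle at each end.
\end{lemma}

\begin{proof}
(1) If $\alpha_j$ is a negative integer, geodesics near $v_j$ have constant
speed for a metric comparable to $|v-v_j|^{\alpha_j-1}|dv|$, and cannot
reach $v_j$ in finite time. Otherwise $u^{\alpha_j}=c_0+c_1|t-t_0|$ with
$c_1\neq0$. If $c_0\neq0$, then $\log u$ has a finite limit, contrary to
$u\to0$. So $c_0=0$, and (1) follows.

(2) Take a saddle $v_0$, write $\alpha=\alpha_0$, $\lambda=\lambda_0$, and
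let $\theta$ be the inverse of the coordinate $u$. Let $\Delta$ be the
largest open disc centred at $0$ to which $\theta$ extends as an injective
holomorphic map into $X\cup\{v_0\}$. It is bounded, since $\theta$ omits at
least two points of $\PP^1$. By analytic continuation $\theta$ is affine on
$\Delta\setminus\{0\}$ for the charts $u^\alpha$. So for
$b\in\partial\Delta$ the curve
$$
c_b(t)=\theta(bt^\lambda),\qquad 0<t<1,
$$
is a geodesic issuing from $v_0$. If some $c_b$ tends to a puncture as
$t\to1$, we are done by (1). We may therefore assume that each $c_b$
accumulates at a point of $X$ as $t\to1$.

We claim that $\theta$ extends across each $b$ as an affine map into $X$.
Use the chart $\tau=(u/b)^\alpha$ near $b$. The curve becomes $\tau=t$, and
it meets $\partial\Delta$ transversely at $\tau=1$ because $\re\lambda>0$.
Choose an affine embedding $\chi$ of the unit disc in $X$, and $t_n\to1$,
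such that $c_b(t_n)=\chi(\sigma_n)$ with $\sigma_n\to0$. Near $\tau=t_n$ we
have
\begin{equation}\label{chi}
\theta=\chi\bigl(\sigma_n+(\tau-t_n)/r_n\bigr)
\end{equation}
for some $r_n\in\C\setminus\{0\}$. If $\liminf(1-t_n)/|r_n|=0$, then for
some large $n$ the right side is defined on $|\tau-1|<2(1-t_n)$ and gives
the extension. If not, then $\sigma_nr_n=o(1-t_n)$. For large $n$ the disc
$|\tau-t_n|\leq|\sigma_nr_n|$ then lies in $\Delta$, and (\ref{chi}) holds
on it. So $\theta$ takes the value $\chi(0)$ at all the points
$t_n-\sigma_nr_n$, which tend to $\partial\Delta$. This contradicts
injectivity, and the claim is proved.

Thus $\theta$ is a local biholomorphism near $\overline\Delta$. By
maximality, $\theta(b)=\theta(b')$ for some $b\neq b'$ in
$\overline\Delta$. Since $\theta$ is injective on $\Delta$, both points lie
on $\partial\Delta$, and the images of the two outward normals are
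opposite. That is, $b\theta'(b)$ is a negative multiple of
$b'\theta'(b')$. As $\dot c_b(1)=\lambda b\theta'(b)$, the geodesics $c_b$
and $c_{b'}$ reach the same point from opposite directions. After an affine
change of parameter they form the required geodesic.
\end{proof}

Let $v_j$ be a saddle and $\lambda=\lambda_j$. On a cone $\{|u|<2\delta\}$
around the corresponding line put $z=\lambda u/\dot u$, the dot being the
derivative along $P$. Then $z=\kappa(u)x^{-\nu}$ with $\kappa$ holomorphic
and nowhere zero. Since $u^{1/\lambda}$ is affine in the time,
\begin{equation}\label{model}
\dot z=1,\qquad \dot u=\lambda u/z.
\end{equation}
We let $z$ vary on the Riemann surface of the logarithm; only arguments in
$(-\pi,2\pi)$ will occur. Each of the $\nu$ branches of $\kappa^a$ defines,
by $x=\kappa(u)^az^{-a}$, a parametrization $(z,u)\mapsto(x,y)$, which we
call a {\em gate}. It is injective over sectors of angle less than $2\pi$.
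For $N>0$ the dilation $p\mapsto N^ap$ reads $(z,u)\mapsto(z/N,u)$.

Let $g$ and $g'$ be gates with exponents $\lambda$ and $\lambda'$. A
{\em connection} from $g$ to $g'$ is a solution $\gamma:(0,2T)\to\C^2$ of
$P$ such that, for small $t>0$,
$$
\gamma(t)=(t,\xi_*t^\lambda)\ \mbox{ in }g,\qquad
\gamma(2T-t)=\bigl(e^{i\pi}t,\eta_*(e^{i\pi}t)^{\lambda'}\bigr)\
\mbox{ in }g'.
$$
The nonzero numbers $\xi_*$ and $\eta_*$ are its {\em initial} and
{\em final parameters}. A dilation changes $T$ to any positive value, and
these parameters vary as $T^{-\lambda}$ and $T^{-\lambda'}$.

The $\nu$ lifts of the geodesic of Lemma \ref{geodesic} are connections,
one from each gate over its initial point. The same is true of the reversed
geodesic. Since there are finitely many gates, {\em there is a cycle of
connections}.

Given a connection and $\xi$ near $\xi_*$, let $\Phi^+(\xi)$ be the value at
time $T$ of the solution which starts as $(t,\xi t^\lambda)$ in $g$. Define
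$\Phi^-(\eta)$ for $\eta$ near $\eta_*$ in the same way, going backward from
time $2T$ in $g'$. These maps are holomorphic immersions.

\begin{lemma}\label{transverse}
The curves $\Phi^+$ and $\Phi^-$ are transverse at $\gamma(T)$.
\end{lemma}

\begin{proof}
Using the flow, continue the time coordinates $z$ of $g$ and of $g'$ along
$\gamma$ to functions $Z^+$ and $Z^-$ near $\gamma(T)$. The two curves lie
in $\{Z^+=T\}$ and $\{Z^-=-T\}$. Let $\EE=x\partial_x+y\partial_y$. The
identities $dz(P)=1$ and $dz(\EE)=-\nu z$ persist under continuation. So at
$\gamma(T)$ the forms $dZ^\pm$ take the values $(1,\mp\nu T)$ on
$(P,\EE)$, and are independent.
\end{proof}

We turn to $F$. It differs from the time one of $P$ by $O(|p|^{k+1})$. By
(\ref{model}), in a gate the point $F(z,u)=(z_1,u_1)$ is given, for
$|u|<\delta$ and $|z|$ large, by
\begin{equation}\label{F}
z_1=z+1+O(|z|^{-a}),\qquad u_1=(z_1/z)^\lambda u+\beta(z,u),
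\end{equation}
with $\beta=O(|z|^{-1-a})$. For a large constant $R$ put
$$
V^+=\{\re z+|\im z|>2R,\ |\arg z|<\pi\},\qquad V^-=e^{i\pi}V^+.
$$
The graphs in the next lemma are the parabolic curves of \cite{E} and
\cite{H}. We repeat their construction because we need its uniformity.

\begin{lemma}\label{curves}
There are holomorphic functions $\phi_\pm=O(|z|^{-a})$ on $V^\pm$ such that
$w_\pm=(u-\phi_\pm(z))z^{-\lambda}$ satisfies
\begin{equation}\label{w}
w_\pm\circ F^{\pm1}=w_\pm\cdot\bigl(1+O(|z|^{-1-a})\bigr)
\end{equation}
on $V^\pm\times\{|u|<\delta\}$, the last factor being holomorphic. The graph
of $\phi_\pm$ is the set of points whose forward orbit under $F^{\pm1}$
stays in this region.
\end{lemma}

\begin{proof}
It suffices to treat the sign $+$, since passing to $F^{-1}$ replaces $P$ by
$-P$ and $z$ by $-z$. Let $V'=\{\re z+2|\im z|>R\}\supset V^+$. A sequence
$z_0=z,z_1,\dots$ with $|z_{n+1}-z_n-1|<1/10$ which starts in $V'$ or in
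$V^+$ stays there. It satisfies $|z_n|\geq n/6$ and $|z_n|\geq|z|-2n$, so
\begin{equation}\label{escape}
|z_n|\geq(|z|+n)/20.
\end{equation}

Let $\phi$ be holomorphic on $V'$ with $|\phi|\leq\delta/2$. Let $f(z)$ be
the first coordinate of $F(z,\phi(z))$, put $z_n=f^n(z)$, and define
$$
\phi^*(z)=-\sum_{n\geq0}(z/z_{n+1})^\lambda\,\beta(z_n,\phi(z_n)).
$$
By (\ref{escape}) and $\re\lambda>0$, the $n$-th term is
$O((|z|+n)^{-1-a})$, uniformly in $\phi$ and $R$. So $\phi^*=O(|z|^{-a})$.
For large $R$, the map $\phi\mapsto\phi^*$ is then a continuous self map of a
convex set which is compact for locally uniform convergence. By the
Schauder--Tychonoff theorem it has a fixed point $\phi_+$. This satisfies
$\phi_+(z_1)=(z_1/z)^\lambda\phi_+(z)+\beta(z,\phi_+(z))$, so $F$ maps its
graph into itself.

The distance from $z\in V^+$ to $\partial V'$ is at least a fixed multiple of
$|z|$. Hence $\phi_+'=O(|z|^{-1-a})$ within distance 2 of $V^+$. For any
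$(z,u)\in V^+\times\{|u|<\delta\}$ it follows that
$$
z_1^\lambda\,(w_+\circ F-w_+)
=\beta+(z_1/z)^\lambda\phi_+(z)-\phi_+(z_1)=O(|z|^{-1-a}).
$$
This function of $u$ vanishes at $\phi_+(z)$. Dividing by $u-\phi_+(z)$ and
using the maximum principle, we get (\ref{w}). Finally, along an orbit which
stays in the region, $w_+=O(|z|^{-\re\lambda})$ tends to $0$. By (\ref{w})
and (\ref{escape}) this happens only if $w_+=0$ from the start.
\end{proof}

From now on $f$ denotes the map of $V^+$ induced by $F$ on the graph of
$\phi_+$. Cauchy's estimate gives $f'=1+O(|z|^{-1-a})$ on $V^+$, so $(f^n)'$
converges uniformly. For a fixed $z_*\in V^+$, the {\em Fatou coordinate}
$\zeta(z)=\lim(f^n(z)-f^n(z_*))$ satisfies
$$
\zeta\circ f=\zeta+1,\qquad \zeta'=1+O(|z|^{-a}),\qquad \zeta=z+o(|z|).
$$
Any $z,z'\in V^+$ are joined in $V^+$ by a path of length at most $2|z-z'|$.
So $\zeta$ is injective if $R$ is large. By Rouch\'e's theorem its image
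contains all the points of large modulus with $|\arg\zeta|\leq2\pi/3$. The
symmetric statements hold on $V^-$.

The two regions $V^\pm$ overlap in the sector
$$
W=\{\im z>|\re z|+2R,\ 0<\arg z<\pi\}.
$$

\begin{lemma}\label{transit}
Consider a connection from $g$ to $g'$ and integers $n_N=TN+O(1)$, where
$N\to\infty$. Let $p_N$ be points of the gate $g$ such that
$$
z(p_N)\in W,\quad |z(p_N)|\to\infty,\quad z(p_N)=o(N),\quad
N^\lambda w_+(p_N)\to\xi,
$$
with $\xi$ in the domain of $\Phi^+$. Then
$$
N^aF^{n_N}(p_N)\to\Phi^+(\xi),\qquad \max_{0\leq n\leq n_N}|F^n(p_N)|\to0.
$$
The same holds with $g'$, $\lambda'$, $w_-$, $F^{-1}$, $\Phi^-$ in place of
$g$, $\lambda$, $w_+$, $F$, $\Phi^+$.
\end{lemma}

\begin{proof}
Write $F^n(p_N)=(z_n,u_n)$. Up to the first time that $|u_n|\geq\delta$, the
formulas (\ref{F}), (\ref{w}) and (\ref{escape}) give, uniformly in $n$,
$$
z_n=z_0+n(1+o(1)),\qquad u_n=o(1)+(\xi+o(1))(z_n/N)^\lambda.
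$$
Fix a small $t>0$. As $\re\lambda>0$, we get $|u_n|<\delta$ for all
$n\leq tN$, and
$$
N^aF^{\lfloor tN\rfloor}(p_N)\to(t,\xi t^\lambda).
$$
On bounded sets we have
$$
N^aF(N^{-a}p)=p+N^{-1}P(p)+O(N^{-1-a}).
$$
This is Euler's scheme for $P$ with step $1/N$, up to a negligible error.
Its convergence on the time interval $[t,T]$ proves both assertions. The
case of $F^{-1}$ is symmetric.
\end{proof}

\section{Proof of Theorem \ref{main}}

In each gate, the gap between the two parabolic curves is measured on $W$ by
\begin{equation}\label{gap}
s(z)=(\phi_+(z)-\phi_-(z))z^{-\lambda}=w_--w_+.
\end{equation}
Call a simple germ {\em split} if $s\not\equiv0$ in every gate. Theorem
\ref{main} is the combination of two propositions.

\begin{proposition}\label{generic}
(1) A simple germ which extends to an automorphism of $\C^2$ is split.

(2) The split germs contain an open and dense subset of $\BB_k$.
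\end{proposition}

\begin{proposition}\label{horseshoe}
A split germ has small horseshoes.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{generic}]
(1) We adapt the argument by which S. Ushiki \cite{U} excludes saddle
connections for entire maps. Parametrize the graphs of $\phi_\pm$ by their
Fatou coordinates. The relation $\psi_\pm(\zeta+1)=F(\psi_\pm(\zeta))$
extends these parametrizations to injective holomorphic immersions
$\psi_\pm:\C\to\C^2$, and
\begin{equation}\label{sectors}
\psi_\pm(\zeta)\to0\quad\mbox{as }\zeta\to\infty\mbox{ with }
|\arg(\pm\zeta)|\leq2\pi/3.
\end{equation}

Assume $s\equiv0$. Glue the two copies of $\C$ by identifying points at which
$\psi_+$ and $\psi_-$ define the same germ of curve. The result $S$ is
connected by the assumption. It is Hausdorff, because two distinct germs of
smooth curves at a point meet only at that point. So $S$ is a Riemann
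surface. It is noncompact, since it is immersed in $\C^2$. As it contains a
copy of $\C$, its universal cover is $\C$.

Each of the two inclusions $\C\to S$ lifts to an injective entire function,
which is onto. So both inclusions are onto, and $\psi_-=\psi_+\circ\ell$
for an affine map $\ell$. Since $\ell$ commutes with $\zeta\mapsto\zeta+1$,
it is a translation. By (\ref{sectors}), $\psi_+$ then tends to $0$ at
infinity in all directions. This contradicts Liouville's theorem.

(2) The simple maps for which no $\alpha_j$ is purely imaginary form an open
subset of $\BB_k$. It is dense, since for fixed $Q$ the $\alpha_j$ can be any
nonzero numbers with sum $\nu$. Near such a map, the saddles and their gates
vary continuously, and $\delta$, $R$ and the estimates of Sect.\ 2 are
uniform. By Montel's theorem and the last assertion of Lemma \ref{curves},
the functions $\phi_\pm$ vary continuously too. So being split is an open
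condition on this subset.

For the density we use the following theorem (\cite{F}): {\em any finite jet
at $0$ of a germ of biholomorphism of $(\C^2,0)$ is the jet of a holomorphic
automorphism of $\C^2$.} Let $F$ be simple and $m\geq k$. Take an
automorphism $G$ with the same $m$-jet, and put
\begin{equation}\label{line}
F_t=F+t(G-F),\qquad t\in\C,\ |t|<2.
\end{equation}
These germs have the same gates, and (\ref{F}) is uniform in $t$. Carrying
out the proof of Lemma \ref{curves} with holomorphic functions of $(z,t)$, we
see that in each gate $s$ is holomorphic in $(z,t)$. By (1) there is $z$ with
$s(z,1)\neq0$, so the zeros of $s(z,\cdot)$ are isolated. Hence $F_t$ is
split for all small $t\neq0$.
\end{proof}

For Proposition \ref{horseshoe} we need to know that the gap takes every
small nonzero value. The reason is that it is almost a periodic function of
the Fatou coordinate. Such asymptotics are familiar from the splitting of
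separatrices (e.\ g.\ \cite{GS}).

\begin{lemma}\label{oscillation}
Assume $s\not\equiv0$ in a gate, and let $D$ be a sufficiently small disc
centred at a point $\omega_*\neq0$. For large $N$ there is a holomorphic map
$z_N:D\to W$ such that
$$
s(z_N(\omega))=\omega N^{-\lambda}.
$$
Moreover $|z_N|/\log N$ is bounded above and below by positive constants, and
$z_N(D)$ has diameter less than $1/2$.
\end{lemma}

\begin{proof}
By (\ref{gap}), $s$ is the restriction of $w_-$ to the graph of $\phi_+$.
Regard it as a function of $\zeta$. By (\ref{w}), on a half strip
$|\re\zeta|\leq3$, $\im\zeta\geq R_1$, we have
$$
s(\zeta+1)=s(\zeta)e^{\rho(\zeta)},\qquad \rho=O(|\zeta|^{-1-a}),
$$
with $\rho$ holomorphic. For $|\re\zeta|<2$ and $\im\zeta>R_1+1$ put
$$
h(\zeta)=\int\frac{\rho(\sigma)\,d\sigma}{e^{2\pi i(\sigma-\zeta)}-1}.
$$
The path runs horizontally from $iR_1$ to the line
$\re\sigma=\re\zeta-1/2$, and then up that line. It can be kept fixed when
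$\zeta$ varies slightly, so $h$ is holomorphic. The residue at $\sigma=\zeta$
gives $h(\zeta+1)-h(\zeta)=\rho(\zeta)$. On the path the denominator has
modulus at least $1$, and it is exponentially large where
$\im\sigma\leq\frac12\im\zeta$. Hence $h\to0$ uniformly as
$\im\zeta\to\infty$.

Now $se^{-h}$ has period one, tends to $0$ as $\im\zeta\to\infty$, and is not
identically zero. It is therefore a nonzero power series in $e^{2\pi i\zeta}$
without constant term. So for some integer $m\geq1$ and some $c\in\C$,
\begin{equation}\label{fourier}
s(\zeta)=\exp\bigl(2\pi im\zeta+c+o(1)\bigr)
\qquad(|\re\zeta|<2,\ \im\zeta\to\infty),
\end{equation}
where the term $o(1)$ is holomorphic. Choose $\zeta_N$ with
$|\re\zeta_N|\leq1/2$ and $\exp(2\pi im\zeta_N+c)=\omega_*N^{-\lambda}$. Then
$$
\im\zeta_N=\frac{\re\lambda}{2\pi m}\log N+O(1).
$$
By (\ref{fourier}) it is enough to solve
$$
2\pi im(\zeta-\zeta_N)+o(1)=\log(\omega/\omega_*).
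$$
Rouch\'e's theorem gives a unique solution in $|\zeta-\zeta_N|<1/10$, and it
is holomorphic in $\omega\in D$. Let $z_N(\omega)$ be the corresponding value
of $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{horseshoe}]
Take a cycle of connections $\gamma_i$ from $g_i$ to $g_{i+1}$, indexed by
$i\in\Z$ with period $r$. Running through it twice if necessary, we may assume
$r\geq2$. From now on $\lambda_i$ is the exponent of $g_i$. Let $2T_i$ be the
duration of $\gamma_i$, let $\xi_i$ and $\eta_{i+1}$ be its initial and final
parameters, and let $\Phi_i^\pm$ be its two curves.

We may dilate the $r$ connections independently. The quotient
$|\xi_i/\eta_i|$ is then proportional to $(T_{i-1}/T_i)^{\re\lambda_i}$. So we
can arrange that the $T_i$ are positive integers and that
$$
\eta_i-\xi_i\neq0\quad\mbox{for all }i.
$$

Let $D_i$ and $D_i'$ be small closed discs centred at $\xi_i$ and $\eta_i$,
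and put $B_i=D_i\times D_i'$. All choices are made with period $r$. Apply Lemma
\ref{oscillation} in $g_i$ with $\omega_*=\eta_i-\xi_i$. For $(\xi,\eta)$ in a
fixed neighbourhood of $B_i$, let $\Psi_i(\xi,\eta)$ be the point of $g_i$ with
$$
z=z_N(\eta-\xi),\qquad u=\phi_+(z)+\xi(z/N)^{\lambda_i}.
$$
We omit $N$ from the notation. Here $u\to0$ as $N\to\infty$, and by
(\ref{gap})
\begin{equation}\label{box}
N^{\lambda_i}w_+(\Psi_i(\xi,\eta))=\xi,\qquad
N^{\lambda_i}w_-(\Psi_i(\xi,\eta))=\eta.
\end{equation}
So $\Psi_i$ is a holomorphic open embedding. Since $z$ varies by less than
$1/2$ on its image, (\ref{F}) gives for large $N$
\begin{equation}\label{free}
F(\Psi_i(B_i))\cap\Psi_i(B_i)=\emptyset.
\end{equation}

We join these boxes by orbits, prescribing one coordinate at each end as in
L. P. Shilnikov's method \cite{Sh}. For $\varepsilon\in\{0,1\}$,
$(\xi,\eta)\in B_i$ and $(\xi',\eta')\in B_{i+1}$, consider the equation
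\begin{equation}\label{match}
N^aF^{T_iN+\varepsilon}(\Psi_i(\xi,\eta))
-N^aF^{-T_iN}(\Psi_{i+1}(\xi',\eta'))=0.
\end{equation}
By (\ref{box}) and Lemma \ref{transit}, as $N\to\infty$ the left side
converges to
$$
\Phi_i^+(\xi)-\Phi_i^-(\eta'),
$$
uniformly near $B_i\times B_{i+1}$, and hence with its derivatives. The orbit
segments involved tend uniformly to the origin. We take $N$ so large that they
lie in a prescribed neighbourhood $U$ of $0$, on which we may assume $F$ to be
injective.

The limit does not depend on $(\eta,\xi')$. By Lemma \ref{transverse}, if the
discs were chosen small, it is a biholomorphic function of $(\xi,\eta')$ near
$D_i\times D_{i+1}'$, vanishing at the centre. So for large $N$ the equation
(\ref{match}) is equivalent to
$$
(\xi,\eta')=H_{i,\varepsilon}(\eta,\xi'),
$$
where $H_{i,\varepsilon}$ tends to the constant $(\xi_i,\eta_{i+1})$ in the
$C^1$ topology. Fix $N$ so that each $H_{i,\varepsilon}$ takes its values in
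the interior of $D_i\times D_{i+1}'$ and has Lipschitz constant at most $1/2$
for the maximum norm.

Given $(\varepsilon_i)\in\{0,1\}^\Z$, the system
\begin{equation}\label{system}
(\xi^i,\eta^{i+1})=H_{i,\varepsilon_i}(\eta^i,\xi^{i+1}),\qquad i\in\Z,
\end{equation}
is the fixed point equation of a contraction of $\prod_iB_i$ for the supremum
distance. It has a unique solution, and each $(\xi^i,\eta^i)$ is interior to
$B_i$. By uniqueness and compactness, the solution depends continuously on
$(\varepsilon_i)$ for the product topologies. The points
$p_i=\Psi_i(\xi^i,\eta^i)$ lie on one orbit, contained in $U$, and
$$
p_{i+1}=F^{2T_iN+\varepsilon_i}(p_i).
$$

Allow only the sequences in which each block
$(\varepsilon_{jr},\dots,\varepsilon_{jr+r-1})$ is either $(1,0,0,\dots,0)$ or
$(0,1,0,\dots,0)$. Both blocks take the same time
$$
L=2N(T_0+\dots+T_{r-1})+1.
$$
Assigning $p_0$ to the sequence of blocks, we get a continuous map
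$\pi:\{0,1\}^\Z\to U$ which carries the shift to $F^L$. Let $\Lambda$ be its
image.

The map $\pi$ is injective. Otherwise, after shifting, two sequences with
different values of $\varepsilon_0$ would give the same $p_0$. Then both
$F^{2T_0N}(p_0)$ and $F^{2T_0N+1}(p_0)$ would lie in $\Psi_1(B_1)$, contrary
to (\ref{free}). So $\pi$ conjugates the shift to $F^L\vert_\Lambda$.

Finally, let $p_0\in\Lambda$ be fixed by $F^{jL}$, so that its sequence of
blocks has period $j$. Any fixed point of $F^{jL}$ close enough to $p_0$ visits
the open sets $\Psi_i({\rm Int}\,B_i)$ at the same times as $p_0$. It therefore
gives a solution of the same system (\ref{system}), and equals $p_0$.
\end{proof}

\section{Examples}

The first example shows that nondegeneracy of the characteristic directions
does not imply flowability in any dimension above one.

\begin{example}
For any $n\geq2$ and $k\geq2$, the polynomial map
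$$
F(x,y,x_3,\dots,x_n)=
\bigl(x+y^k,\ y+(x+y^k)^k,\ x_3+x_3^k,\dots,x_n+x_n^k\bigr)
$$
has only nondegenerate characteristic directions, and its germ at $0$ is not
flowable.
\end{example}

Here $P=(y^k,x^k,x_3^k,\dots,x_n^k)$ vanishes only at $0$, which gives the
first assertion. For $n=2$ we have $Q(v)=1-v^{k+1}$, so $F$ is simple. It is a
composite of two shears, and Theorem \ref{main} (2) applies. For $n>2$ use the
same horseshoes in the invariant plane $x_3=\dots=x_n=0$. Their periodic points
remain isolated, since $0$ is an isolated fixed point of every iterate of
$x\mapsto x+x^k$.

\begin{example}
For any simple germ $F$ of order $k$ and any $m\geq k$, there are two germs
with the same $m$-jet as $F$ which are not topologically conjugate to each
other.
\end{example}

The germ $F$ is the time one of a formal vector field. Truncating this field at
degree $m$ and taking the time one, we get a flowable germ with the same
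$m$-jet. On the other hand, the germ $F_t$ of (\ref{line}) has that jet too, and
is split for small $t\neq0$. By Proposition \ref{horseshoe} it is not flowable.

\end{document}
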